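\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\sech}{sech}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bR}{\mathbf R}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Inelasticity of Ion Acoustic Soliton Collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every $N$-soliton solution of the KdV equation is shown to continue to an exact solution of the ion acoustic plasma equations, which starts as a pure sum of solitary waves at $t=-\infty$ and passes through the whole interaction. Waves of amplitude $\ep^2$ leave behind a dispersive wave of relative size $\ep^4$, whose profile is given by an explicit integral. The profile is nonzero for any two distinct speeds, and for almost all speeds when $N\ge3$. In a collision of two waves the larger gains and the smaller loses, by relative amounts of exact order $\ep^8$.
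\end{abstract}

\section{Introduction}

Cold ions of density $n$ and velocity $v$, moving in the electric potential $\varphi$, obey
\begin{equation}\label{plasma}
n_t+(nv)_x=0,\qquad v_t+\Big(\frac{v^2}2+\varphi\Big)_x=0,\qquad \varphi_{xx}-e^\varphi+n=0 .
\end{equation}

Li and Sattinger \cite{LS} computed the overtaking collision of two solitary waves of \eqref{plasma}. Their solution stayed near a two-soliton solution of the Korteweg--de Vries (KdV) equation, and left a very small wave behind it. They also discussed a question of Moser and Sachs: whether KdV multi-solitons extend to exact solutions of the full equations on a half-line of time. We answer that question for \eqref{plasma}, prove both observations at small amplitude, and determine the trailing wave.

Label the ions by the mass coordinate $y$, where $dy=n\,dx-nv\,dt$, and set
\[
h=\ep^2,\quad X=\ep(y-t),\quad T=\tfrac12\ep^3t,\quad 1-\frac1n=hr,\quad v=h\nu .
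\]
Write $\p=\p_X$, $J=(1-h\p^2)^{-1/2}$ and $U=(r,\nu)$. Fix an integer $m\ge2$ and put $\|U\|=\|r\|_{H^m}+\|J^{-1}\nu\|_{H^m}$. The solitary wave of speed $1+hc/2$ is $\bR_c(X-cT)$, where
\[
\bR_c=\big(R_c,(1+\tfrac12hc)R_c\big),\quad R_c=3Q_c+O(h),\quad Q_c=\frac c2\sech^2\frac{\sqrt c\,X}2 .
\]

Fix $N\ge2$, wave numbers $0<k_1<\dots<k_N$ and real phases $\alpha_j$, and let $c_j=k_j^2$. The $N$-soliton solution of $u_T+6uu_X+u_{XXX}=0$ is
\begin{equation}\label{nsol}
\begin{gathered}
u=2\p^2\log\tau,\qquad \tau=\sum_{I\subset\{1,\dots,N\}}\Delta_IE_I,\qquad E_I=\prod_{j\in I}E_j,\\
E_j=e^{k_j(X-c_jT-\alpha_j)},\qquad \Delta_I=\prod_{i<j\in I}\Big(\frac{k_i-k_j}{k_i+k_j}\Big)^2 .
\end{gathered}
\end{equation}
As $T\to\pm\infty$ it converges exponentially to $\sum_jQ_{c_j}(X-c_jT-\xi_j^\pm)$, with certain constants $\xi_j^\pm$. The corresponding incoming plasma waves are
\[
\bR^-(T)=\sum_j\bR_{c_j}(\cdot-c_jT-\xi_j^-).
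\]

Throughout, $\gamma>0$ is a small constant depending only on the $k_j$, and
\[
\ell=\log(1/h),\qquad A_0=5/\gamma .
\]
The number $A>A_0$ is arbitrary, and $0<h<h_0(u,m,A)$. For $|T|\ge A_0\ell$ the overlap of the waves is $O(h^5)$, so the collision lies well inside $|T|\le A\ell$.

\begin{theorem}\label{thm1}
There is exactly one solution $U_h$ of the plasma equations on $-\infty<T\le A\ell$ such that $\|U_h(T)-\bR^-(T)\|=O(e^{\gamma T})$ as $T\to-\infty$. If $x$ is normalized by $x\to y$ as $t\to-\infty$, then
\[
n-1,\ v,\ \varphi\ =\ 3\ep^2u\big(\ep(x-t),\tfrac12\ep^3t\big)+O(\ep^4),
\]
uniformly for $x\in\mathbb R$ and $T\le A\ell$.
\end{theorem}

The reflection $(x,t)\mapsto(-x,-t)$ gives the same result on a forward half-line.

\begin{theorem}\label{thm2}
Let $f$ be the Schwartz function defined by \eqref{fhat} below, and let $w=e^{-T\p^3}f$. Let $U$ be a solution with $\|U(T_0)-\bR^-(T_0)\|\le h^3$ at some $T_0\in[-A\ell,-A_0\ell]$. Then $U$ exists up to $T=A\ell$, and, uniformly for $A_0\ell\le T\le A\ell$,
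\begin{equation}\label{out}
\Big\|U(T)-\sum_j\bR_{c_j^+}(\cdot-X_j)-h^2(w,w)\Big\|=o(h^2)\qquad(h\to0),
\end{equation}
where $c_j^+(T)=c_j+O(h^2)$ and $X_j(T)=c_jT+\xi_j^++O(h)$.

If $N=2$, then $f\ne0$. If $N\ge3$, then $f\neq0$ for all phases, provided $(k_1,\dots,k_N)$ lies outside a set of measure zero.
\end{theorem}

The theorem covers $U_h$, and also the superposed initial data used in \cite{LS}. It shows that the wave left behind has size
\[
\|\nu(T)\|_{L^2(X<0)}=\ep^4\big(\|f\|_2+o(1)\big).
\]

\begin{theorem}\label{thm3}
Let $N=2$, and suppose that $U=U_h$ or that $U(T_0)=\bR^-(T_0)$. Normalize $c_j^+$ and $X_j$ in \eqref{out} by the orthogonality conditions \eqref{orth}. Then
\[
\frac{c_2^+-c_2}{\ep^8}\to\frac{\|f'\|_2^2+c_1\|f\|_2^2}{9k_2(c_2-c_1)}>0,\qquad
\frac{c_1^+-c_1}{\ep^8}\to-\frac{\|f'\|_2^2+c_2\|f\|_2^2}{9k_1(c_2-c_1)}<0 .
\]
\end{theorem}

In \S\ref{kdvapprox} we carry the KdV approximation two orders further and apply Kodama's normal form. The linearized KdV equation is treated in \S\ref{lin}, and in \S\ref{tail} we compute $f$ and show that it does not vanish. An approximate solution is matched to the exact solitary waves in \S\ref{sol}. The error estimates, and with them the three theorems, are proved in \S\ref{comp}. Earlier work is discussed in \S\ref{conclusion}.

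\section{The KdV Approximation}\label{kdvapprox}

Let $P=e^\varphi-1-\frac12\varphi_x^2$. Poisson's equation gives $P_x=n\varphi_x$, so $P_y=\varphi_x$ and $P_{yy}=e^\varphi/n-1$. Thus \eqref{plasma} becomes
\begin{equation}\label{lag}
(1/n)_t=v_y,\qquad v_t=-P_y,\qquad \frac1n=\frac{1+P_{yy}}{1+P+\frac12P_y^2}.
\end{equation}
Conversely, a small solution of \eqref{lag} gives a solution of \eqref{plasma} through $dx=dy/n+v\,dt$ and $e^\varphi=1+P+\frac12P_y^2$. With $P=hp$, the scaled equations are
\begin{gather}
r_T=\frac2h(r-\nu)_X,\qquad \nu_T=\frac2h(\nu-p)_X,\label{scaled}\\
p=J^2(r+hG),\qquad G=rp-\tfrac12(1-hr)(\ep p_X)^2 .\label{const}
\end{gather}

The operators $J$ and $\ep J\p$ have norm at most one. Hence, for $r$ in a bounded subset of $H^l$, $l\ge1$, and $h$ small, \eqref{const} is a fixed point problem for $G$ with contraction constant $O(h)$. Its solution $G_h(r)$ is smooth in $r$, and
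\begin{equation}\label{G}
G_h(r)=rJ^2r-\tfrac12(\ep\p J^2r)^2+O(h),
\end{equation}
where the derivative of the remainder with respect to $r$ is also $O(h)$.

The kernel of $J^2$ is $e^{-|X|/\ep}/2\ep$, so the contraction also works with exponential weights. Suppose that functions $r^{(j)}$ decay exponentially about widely separated points. Then $\sum G_h(r^{(j)})$ solves the problem for $\sum r^{(j)}$ up to products of separated functions. Thus $G_h$ is \emph{almost additive}: $G_h(\sum r^{(j)})-\sum G_h(r^{(j)})$ is exponentially small in the separation, uniformly in $h$.

Put $r=a+b$, $\nu=J(a-b)$ and $Z=(a,b)$. The $H^m$ norm of $Z$ is equivalent to $\|U\|$, and \eqref{scaled} reads
\begin{equation}\label{diag}
Z_T=\cA Z+\be\,J\p\,G_h(a+b),\qquad \cA=\frac2h\begin{pmatrix}1-J&0\\0&1+J\end{pmatrix}\p,\qquad \be=\binom{-1}{1}.
\end{equation}
Here $\cA$ is skew-adjoint and, for fixed $h$, the nonlinearity is locally Lipschitz on $H^m$. Solutions are therefore unique, and they continue as long as they stay in a fixed ball.

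We now expand in $h$, writing $r_i=\p^ir$. Let
\[
B_h(r)=(p-r)/h=J^2\big(r_2+G_h(r)\big).
\]
Iterating $p=r+h(p_{XX}+rp)-\frac12h^2(1-hr)p_X^2$ gives $B_h=B_0+hB_1+h^2B_2+O(h^3)$ in $H^l$, for $r$ bounded in $H^{l+8}$, with
\begin{align*}
B_0&=r_2+r^2,\qquad B_1=r_4+3rr_2+\tfrac32r_1^2+r^3,\\
B_2&=r_6+4rr_4+8r_1r_3+6r_2^2+6r^2r_2+6rr_1^2+r^4 .
\end{align*}
We seek waves with $\nu=r+\frac h2F[r]$, where $F=F_0+hF_1+h^2F_2$. The residuals of the two equations \eqref{scaled} are then
\begin{equation}\label{res}
\varrho=r_T+\p F\qquad\text{and}\qquad \big(1+\tfrac h2DF\big)\varrho-2\big(\p F+\tfrac h4DF\,\p F-\p B_h\big),
\end{equation}
where $DF$ is the linearization of $F$. So we require
\begin{equation}\label{slave}
\p F+\tfrac h4DF\,\p F=\p B_h+O(h^3).
\end{equation}
This holds if $F_0=B_0$ and $F_i=B_i-\frac14C_i$, where $\p C_1=DF_0\,\p F_0$ and $\p C_2=DF_0\,\p F_1+DF_1\,\p F_0$. Both right sides turn out to be exact derivatives:
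\begin{align*}
C_1&=r_4+4rr_2+r_1^2+\tfrac43r^3,\\
F_1&=\tfrac34r_4+2rr_2+\tfrac54r_1^2+\tfrac23r^3,\\
C_2&=\tfrac32r_6+7rr_4+\tfrac{23}2r_1r_3+\tfrac{21}2r_2^2+12r^2r_2+9rr_1^2+2r^4,\\
F_2&=\tfrac58r_6+\tfrac94rr_4+\tfrac{41}8r_1r_3+\tfrac{27}8r_2^2+3r^2r_2+\tfrac{15}4rr_1^2+\tfrac12r^4 .
\end{align*}

With $r=3q$ we have $\varrho=3(q_T+K_3+hK^{(1)}+h^2K^{(2)})$, where $K_3=q_3+6qq_1$,
\begin{align*}
K^{(1)}&=a_1q_5+a_2qq_3+a_3q_1q_2+a_4q^2q_1,\\
K^{(2)}&=b_1q_7+b_2qq_5+b_3q_1q_4+b_4q^2q_3+b_5q_2q_3+b_6qq_1q_2+b_7q^3q_1+b_8q_1^3,
\end{align*}
and
\begin{equation}\label{coef}
(a_i)=\big(\tfrac34,6,\tfrac{27}2,18\big),\qquad
(b_i)=\big(\tfrac58,\tfrac{27}4,\tfrac{177}8,27,\tfrac{285}8,\tfrac{243}2,54,\tfrac{135}4\big).
\end{equation}
Let $K_5=q_5+\cdots$ and $K_7=q_7+\cdots$ be the next two flows of the KdV hierarchy, and let $\p^{-1}=\int_{-\infty}^X$. We quote the following algebraic identity from \cite[Proposition 3.1, Lemma 5.1 and its proof]{HK}.

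\begin{theorem}[Kodama]\label{kodama}
For arbitrary coefficients $a_i$ and $b_i$, define
\begin{align*}
\mu_0(K^{(2)})&=-560b_1+170b_2-60b_3-8b_4+24b_5-9b_6+3b_7+24b_8,\\
\mu&=\mu_0(K^{(2)})+\tfrac{10}3a_1(240a_1-67a_2+6a_4)\\
&\qquad+\tfrac13a_2(4a_2+30a_3+a_4)-a_3(2a_3+a_4).
\end{align*}
Let $\Theta$ be any polynomial of the same form as $K^{(2)}$, with no linear term and with $\mu_0(\Theta)=1$. There is a substitution $q=\Phi_h[\tilde u]=\tilde u+h\phi_1+h^2\phi_2$ which takes rapidly decreasing solutions of $\tilde u_T+K_3+ha_1K_5+h^2b_1K_7=0$ to solutions of
\[
q_T+K_3+hK^{(1)}+h^2K^{(2)}=h^2\mu\,\Theta[\tilde u]+h^3\phi_3 .
\]
The $\phi_i$ are polynomials in $\tilde u$, its derivatives, $\p^{-1}\tilde u$ and $\p^{-1}(\tilde u^2)$, and $\phi_3$ is also polynomial in $h$. Each monomial has $\tilde u$ or one of its derivatives as a factor.
\end{theorem}

For \eqref{coef} we find
\[
\mu=-\tfrac{25}2-285+894-\tfrac{1215}2=-11 .
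\]
This agrees with the value $-33/20$ which Zarmi \cite[(2.7), (5.5)]{Z} obtained in Eulerian variables, since his constant is $3\mu/20$.

Following \cite{VZ,Z}, we choose $\Theta$ so that it vanishes on single solitons. The polynomial
\[
W[q]=qq_2-q_1^2+q^3
\]
vanishes on every $Q_c$, and $\mu_0(q_1W)=-9-24+3=-30$. We take $\Theta=-q_1W/30$, so that $\mu\Theta=\frac{11}{30}q_1W$.

\section{The linearized KdV equation}\label{lin}

Let $\cL z=z_T+z_{XXX}+6(uz)_X$. By the usual energy estimate, $\cL z=0$ has a propagator $S_0(T,s)$ on each $H^l$, $l\ge0$. Its representation by squared eigenfunctions is due to Sachs \cite{S}; see also \cite{HS}. We derive the form of it that we need.

Call a function \emph{localized} if it and all its derivatives are $O(\sum_je^{-k_1|X-c_jT|/2})$. The functions $\theta_I=\Delta_IE_I/\tau$ are positive and sum to one. Since $\tau$ is comparable to $\prod(1+E_j)$, the derivatives of $\theta_I$ are localized, and so is $\theta_I\theta_{I'}$ for $I\ne I'$. The Jost solution for the potential $u$ is
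\[
\psi_\lambda=e^{(\lambda X-\lambda^3T)/2}\,\Pi(\lambda),\qquad \Pi=\sum_I\theta_I\Pi_I,\qquad \Pi_I(\lambda)=\prod_{j\in I}(\lambda-k_j)\prod_{j\notin I}(\lambda+k_j),
\]
and $g=\psi_\lambda^2$ satisfies $\cL'g:=g_T+g_{XXX}+6ug_X=0$ \cite{GGKM}.

Write $\Pi^2=\sum_{i=0}^{2N}d_i(X,T)\lambda^i$, and let $\cD=\sum d_i\p^i$ and $\cL_0=\p_T+\p^3$. The operator $\cL'\cD-\cD\cL_0$ involves only $X$-derivatives and annihilates every $e^{\lambda X-\lambda^3T}$, so it is zero. Since $\cL\p=\p\cL'$ and $\cL'=-\cL^*$, we get
\begin{equation}\label{inter}
\cL\,\p\cD=\p\cD\,\cL_0,\qquad \cD^*\cL=\cL_0\cD^* .
\end{equation}

\begin{lemma}\label{lkdv}
For every integer $l\ge0$, we have $\|S_0(T,s)\|_{H^l\to H^l}\le C_l(1+|T-s|)$. Moreover, if $z$ is an $H^l$ solution of $\cL z=0$, then as $T\to+\infty$,
\begin{equation}\label{scat}
z=e^{-T\p^3}f+\sum_j\big(\beta_j(T)\p+\bar\beta_j\p_c\big)Q_{c_j}(X-c_jT-\xi_j^+)+o(1)
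\end{equation}
in $H^l$. Here $f=\Pi_\emptyset(-\p)^{-2}\cD^*z(0)$, $\beta_j=O(T)$, the $\bar\beta_j$ are constants, and $\p_c$ acts on the profile only.
\end{lemma}

\begin{proof}
Every $H^l$ solution of $\cL_0g=0$ satisfies
\begin{equation}\label{airy}
\|g(T)\|_{H^l(X>0)}\to0\qquad(T\to+\infty).
\end{equation}
This follows by nonstationary phase if $\hat g\in C_0^\infty(\mathbb R\setminus0)$, and in general by density. As the $L^2$ norm is conserved, a solution of $\cL_0g=0$ which is localized, up to a factor $1+|T|$, must vanish.

Call the linear combinations of $\p_{\alpha_j}u$ and $\p_{k_j}u$ \emph{tangent solutions}. They solve $\cL z=0$. The $2N$ functions $\p_{\alpha_j}u$ and $\p_{k_j}u-2k_jT\p_{\alpha_j}u$ are localized. As $T\to\pm\infty$ they approach fixed independent combinations of the translated profiles $\p Q_{c_j}$ and $\p_cQ_{c_j}$. By uniqueness they are independent at each finite time too. So their Gram matrix and its inverse are bounded, and every tangent solution obeys
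\begin{equation}\label{tang}
\|z(T)\|_{H^l}\le C(1+|T-s|)\|z(s)\|_2 .
\end{equation}
By \eqref{inter} and the first paragraph, $\cD^*$ annihilates the tangent solutions. Since $\cD^*$ is monic of order $2N$, they make up its kernel at each time.

Let $\chi(\lambda)=\prod(k_j^2-\lambda^2)$. This equals $\Pi_I(\lambda)\Pi_I(-\lambda)$ for each $I$, so $\Pi(\lambda)\Pi(-\lambda)-\chi(\lambda)$ is localized. For imaginary $\lambda$ it follows that $\cD^*\p\psi_\lambda^2-\lambda\chi(\lambda)^2e^{\lambda X-\lambda^3T}$ is a localized solution of $\cL_0g=0$, hence zero. Therefore
\begin{equation}\label{DD}
\cD^*\p\cD=\chi(\p)^2\p .
\end{equation}

Write $\p\cD=\mathcal E\p+e$, where $e=\p d_0$ and $\mathcal E$ is a differential operator of order $2N$. Applying \eqref{inter} and \eqref{DD} to the constant $1$ shows that $e$ is a tangent solution. It is bounded in time, so $e=\sum e_j$, with $e_j$ a constant multiple of $\p_{\alpha_j}u$. Each $e_j$ decays exponentially in $|X-c_jT|$, together with its derivatives.

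Now let $\cL z=0$, and put $\Gamma=\chi(\p)^{-2}\cD^*z$. Then $\cL_0\Gamma=0$ and $\|\Gamma\|_{H^{l+2N}}\le C\|z(s)\|_{H^l}$. The primitives
\[
\Gamma_j=\int_{c_jT}^X\Gamma\,dX'+\int_s^T(c_j\Gamma-\Gamma_{XX})(c_jT',T')\,dT'
\]
solve $\cL_0\Gamma_j=0$ and differ from each other by constants. By \eqref{inter} and \eqref{DD}, the function
\[
\tilde z=\mathcal E\Gamma+\sum_je_j\Gamma_j=\p\cD\Gamma_1+\sum_j(\Gamma_j-\Gamma_1)e_j
\]
satisfies $\cL\tilde z=0$ and $\cD^*\tilde z=\cD^*z$. So $z-\tilde z$ is a tangent solution. Since $2N\ge4$, both $\Gamma$ and $\Gamma_{XX}$ are bounded, and $\|\tilde z(T)\|_{H^l}\le C(1+|T-s|)\|z(s)\|_{H^l}$. With \eqref{tang}, this proves the bound on $S_0$.

As $T\to+\infty$, the coefficients of $\mathcal E$ tend to those of $\Pi_\emptyset(\p)^2$, uniformly on $X<0$. By \eqref{airy}, $\mathcal E\Gamma=\Pi_\emptyset(\p)^2\Gamma+o(1)$ and $e_j\int_{c_jT}^X\Gamma=o(1)$. What remains of $z$ is a tangent solution plus multiples of the $e_j$ with coefficients $O(T)$. This gives \eqref{scat}.
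\end{proof}

\section{The trailing wave}\label{tail}

The function $W=W[u]$ is localized, and $W[Q_c]=0$. Hence $W$ and its derivatives are $O(e^{-\gamma(|X|+|T|)})$. Define
\begin{equation}\label{z}
z(T)=-\frac{11}{10}\int_{-\infty}^TS_0(T,s)(u_XW)(s)\,ds .
\end{equation}
By Lemma \ref{lkdv}, in every $H^l$ we have $z=O(e^{\gamma T})$ for $T\le0$ and $z=O(1+T)$ for $T\ge0$. As $T\to+\infty$, $z$ approaches the homogeneous solution obtained by integrating over all $s$. So $z$ satisfies \eqref{scat}. By \eqref{inter}, its profile $f$ is given by
\begin{equation}\label{fhat}
\int e^{-i\xi X}f\,dX=-\frac{11}{10}\,\frac{\cM(-i\xi)}{\prod_j(k_j-i\xi)^2},\qquad
\cM(\lambda)=\iint u_XW\,\psi_\lambda^2\,dX\,dT .
\end{equation}
Each $d_iu_XW$ is a Schwartz function of $(X,T)$, so $f$ is a Schwartz function. Also $\cM$ is analytic near $0$. We show that $\cM$ is not identically zero by finding a pole of its continuation.

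Let $\gamma_{ij}=k_i|c_i-c_j|$, and let $\Sigma_j$ be the set of sums $\sum_{i\ne j}n_i\gamma_{ij}$ with integers $n_i\ge0$. The number
\[
\lambda_*=\tfrac12\Big(k_{N-1}+\sqrt{4k_N^2-3k_{N-1}^2}\Big)>k_N
\]
is a root of $\lambda(\lambda^2-c_N)=\gamma_{N-1,N}$.

\begin{theorem}\label{pole}
Suppose that $\gamma_{N-1,N}$ is not of the form $\sum_{i\le N-2}n_i\gamma_{iN}$ with integers $n_i\ge0$, and that $\lambda_*(\lambda_*^2-c_j)\notin\Sigma_j$ for $j<N$. Then $\cM$ extends to a meromorphic function on $\mathbb C$ with a pole at $\lambda_*$.
\end{theorem}

\begin{proof}
The lines $X=c_jT$ cut the plane into $2N$ sectors. In the sector spanned by $\mathbf d=\pm(c_j,1)$ and $\mathbf d'=\pm(c_{j'},1)$, write $(X,T)=s\mathbf d+s'\mathbf d'$ with $s,s'>0$. Then $\lambda X-\lambda^3T=s\Omega+s'\Omega'$, where $\Omega=\pm\lambda(c_j-\lambda^2)$ and $\Omega'=\pm\lambda(c_{j'}-\lambda^2)$.

The function $\Psi=u_XW\Pi^2$ is a polynomial in $\lambda$ and the $\theta_I$. In the sector it is therefore a smooth function, on the closed cube $[0,1]^N$, of the variables
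\[
e^{-k_i|X-c_iT|}=e^{-s\gamma_{ij}-s'\gamma_{ij'}},\qquad i=1,\dots,N .
\]
The $j$th variable depends only on $s'$, the $j'$th only on $s$, and the others decay in both. Apply Taylor's formula to high order in each variable separately. For any given $M$, this writes $\Psi$ as a finite sum of terms of the forms
\[
C e^{-sg-s'g'},\qquad e^{-sg}\omega(s'),\qquad \omega(s)e^{-s'g'},\qquad O(e^{-M(s+s')}),
\]
each polynomial in $\lambda$, with $g\in\Sigma_j$, $g'\in\Sigma_{j'}$ and $\omega(s)=O(e^{-Ms})$. Since $\Psi$ decays exponentially, we have $g,g'>0$ after collecting like terms. Termwise integration continues $\cM$ meromorphically to any given disc. The only singularities come from the factors $(g-\Omega)^{-1}$ and $(g'-\Omega')^{-1}$.

At $\lambda=\lambda_*$ the rays with $T>0$ have $\Omega<0$ and give no singularity. By the second hypothesis, neither do the rays with $T<0$ and $j<N$. There remains the ray $X=c_NT$, $T<0$, with $g=\gamma_{N-1,N}$. In the two sectors next to it, the first $N-1$ variables are constant multiples of $E_1,\dots,E_{N-1}$. By the first hypothesis, the exponent $g$ comes only from the Taylor term $\Psi_1$ which is linear in $E_{N-1}$ and of degree zero in $E_1,\dots,E_{N-2}$.

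The function $\Psi_1e^{\lambda_*X-\lambda_*^3T}$ depends only on $X-c_NT=\pm s'|c_{j'}-c_N|$, and the Jacobian in each sector is $|c_{j'}-c_N|$. Adding the two sectors, we obtain
\begin{equation}\label{residue}
\lim_{\lambda\to\lambda_*}\big(\gamma_{N-1,N}-\lambda(\lambda^2-c_N)\big)\cM(\lambda)=\int_{\mathbb R}\Psi_1e^{\lambda_*X-\lambda_*^3T}\,dX,
\end{equation}
provided this integral converges absolutely.

To find $\Psi_1$ we may set $E_1=\dots=E_{N-2}=0$. From $u=2\p^2\log\tau$ one has $W=4\tau^{-3}\det(\p^{i+j}\tau)_{i,j=0}^2$. For two solitons the Cauchy--Binet formula turns this into
\[
W=4k_{N-1}^2k_N^2(k_N-k_{N-1})^2\,\frac{E_{N-1}E_N}{\tau^2}.
\]
So $u_X$ and $\Pi$ may be evaluated at $E_{N-1}=0$. Put $E_N=e^{2\vartheta}$, $\kappa=k_{N-1}/k_N$, $\beta=\lambda_*/k_N$ and $\sigma=\kappa+\beta$. Then $\kappa^2-\kappa\beta+\beta^2=1$, so $\sigma^2=4-3(\beta-\kappa)^2$. Since $0<\kappa<1<\beta$,
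\begin{equation}\label{sigma}
1<\sigma<2 .
\end{equation}
The integral in \eqref{residue} is a nonzero multiple of
\[
\mathcal J=\int e^{2\sigma\vartheta}\sech^4\vartheta\,\tanh\vartheta\,(\beta-\tanh\vartheta)^2\,d\vartheta ,
\]
which converges absolutely by \eqref{sigma}.

For $i=2,3$ let $I_i=\int e^{2\sigma\vartheta}\sech^{2i}\vartheta\,d\vartheta$. Integration by parts gives
\[
\int e^{2\sigma\vartheta}\sech^{2i}\vartheta\tanh\vartheta\,d\vartheta=\frac\sigma iI_i,\qquad (4-\sigma^2)I_2=5I_3 .
\]
Hence $\mathcal J=\big(\frac\sigma2(\beta^2+1)-2\beta\big)I_2+\big(2\beta-\frac\sigma3\big)I_3$. Because $\beta^2=\beta\sigma+(1-\sigma^2)/3$, the coefficient of $I_2$ equals $(4-\sigma^2)(\frac\sigma6-\frac\beta2)$. Therefore
\[
\mathcal J=\tfrac12(\sigma-\beta)I_3=\tfrac12\kappa I_3>0 .\qedhere
\]
\end{proof}

\begin{corollary}\label{nonzero}
If $N=2$, then $f\ne0$. If $N\ge3$, then $f\ne0$ for almost every $(k_1,\dots,k_N)$ and all phases.
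\end{corollary}

\begin{proof}
We have $\lambda_*(\lambda_*^2-c_j)=\gamma_{N-1,N}+\lambda_*(c_N-c_j)$. For $N=2$ and $j=1$ this equals $\sigma\gamma_{21}$, which is not in $\Sigma_1$ by \eqref{sigma}. The first hypothesis is then trivial.

For $N\ge3$ the hypotheses exclude countably many real analytic equations in the $k_i$. None is an identity. Indeed, $\gamma_{iN}$ does not involve $k_{N-1}$ when $i\le N-2$, and $\lambda_*$ is not a rational function of the $k_i$. Each equation therefore defines a null set.
\end{proof}

\section{Solitary waves}\label{sol}

A decaying solution of \eqref{scaled} which depends on $X-cT$ has $\nu=(1+hc/2)r$ and $p=\Lambda r$, where $\Lambda=(1+hc/2)^2$. By \eqref{const}, its profile satisfies
\[
R''+R^2-\tfrac12h\Lambda(1-hR)R'^2=\Lambda^{-1}\big(c+\tfrac14hc^2\big)R .
\]
At $h=0$ this has the solution $3Q_c$. The linearization there is $\p^2+6Q_c-c$, whose decaying kernel is spanned by the odd function $Q_c'$. The implicit function theorem, in a space of even, exponentially decaying functions, gives $R_c$ as a smooth function of $(c,h)$; compare \cite{BK}. In the rest of this section all estimates hold in any fixed $H^l$.

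We have $B_h(R_c)=(c+hc^2/4)R_c$ and $DF\,R_c'=\p F[R_c]$. So \eqref{slave} says that $g=\p(F[R_c]-cR_c)$ satisfies $g+\frac h4(c+DF)g=O(h^3)$. Iterating, and using the exponential decay, we get
\begin{equation}\label{tw}
F[R_c]=cR_c+O(h^3).
\end{equation}

Define $k_j(h)=k_j+O(h)$ by $k^2+\frac34hk^4+\frac58h^2k^6=c_j$. Let $\tilde u$ be given by \eqref{nsol} with wave numbers $k_j(h)$, the original speeds $c_j$, and smooth phases $\alpha_j(h)=\alpha_j+O(h)$. This is the $N$-soliton solution of $\tilde u_T+K_3+\frac34hK_5+\frac58h^2K_7=0$.

Set $\bar r=3\Phi_h[\tilde u]$. This function and its $h$-derivatives are localized, uniformly in $h$. By Theorem \ref{kodama}, uniformly in $T$,
\begin{equation}\label{rbar}
\bar r=3u+O(h),\qquad \bar r_T+\p F[\bar r]=\tfrac{11}{10}h^2u_XW+O(h^3).
\end{equation}

\begin{lemma}\label{match}
The phases $\alpha_j(h)$ can be chosen so that, for $\pm T\ge A_0\ell$,
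\[
\bar r=\sum_jR_{c_j}\big(X-c_jT-\xi_j^\pm(h)\big)+O(h^3),
\]
with $\xi_j^-(h)=\xi_j^-$ and $\xi_j^+(h)=\xi_j^++O(h)$.
\end{lemma}

\begin{proof}
As $T\to\pm\infty$, $\tilde u$ splits into solitons. Near each of them, the others contribute only constants to $\p^{-1}\tilde u$ and $\p^{-1}(\tilde u^2)$, up to exponentially small terms. Thus $\bar r=\sum_j\rho_j^\pm(X-c_jT;h)+O(e^{-\gamma|T|})$, with exponentially decaying profiles which are smooth in $h$. This expansion may be differentiated in $T$.

Passing to the limit in \eqref{rbar} shows that $\rho_j^\pm$ satisfies \eqref{tw} with $c=c_j$. At $h=0$ it is a translate of $3Q_{c_j}$. Suppose it agrees with a translate of $R_{c_j}$ modulo $h^i$, where $i=1$ or $2$. The difference of the coefficients of $h^i$ then lies in the kernel of the linearization, and a further translation of size $O(h^i)$ removes it. So the two agree modulo $h^3$.

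Finally, changing $\alpha_j(h)$ translates $\rho_j^\pm$ and leaves the other profiles unchanged. We can therefore arrange that $\xi_j^-(h)=\xi_j^-$.
\end{proof}

With $z$ from \eqref{z}, the approximate solution is
\[
r^a=\bar r+h^2z,\qquad U^a=\big(r^a,\ r^a+\tfrac h2F[r^a]\big).
\]
The linearization of $r_T+\p F_0$ at $3u$ is $\cL$, so $h^2z$ cancels the term of order $h^2$ in \eqref{rbar}. Also $z=O(\ell)$ for $T\le A\ell$. By \eqref{res} and \eqref{slave},
\begin{equation}\label{resid}
U^a\ \text{satisfies \eqref{scaled} with residual } O(h^3\ell)\quad\text{for }T\le A\ell .
\end{equation}
By Lemma \ref{match}, \eqref{tw} and the decay of $z$,
\begin{equation}\label{start}
\|U^a(T)-\bR^-(T)\|\le Ch^3\quad\text{for }T\le-A_0\ell .
\end{equation}

\section{Comparison with KdV}\label{comp}

By \eqref{G}, if $\|r-3u\|_{H^m}\le Mh$ then
\begin{equation}\label{V}
\|DG_h(r)-V\|_{H^m\to H^m}\le C_Mh,\qquad V=3u(1+J^2)-3hu_X\p J^2 .
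\end{equation}
Let $S(T,s)$ be the propagator of
\begin{equation}\label{linEP}
Z_T=\cA Z+\be\,J\p\,V(a+b).
\end{equation}
A growth bound $e^{C(T-s)}$ with a large constant $C$ would not allow integration from $T=-\infty$, nor over a time $A\ell$. We show that the rate is in fact arbitrarily small. Long right-moving waves follow the linearized KdV equation, and all other waves cross the solitons too fast to be affected.

\begin{theorem}\label{growth}
For each $\delta>0$ there are $C$ and $h_0$ such that $\|S(T,s)\|_{H^m\to H^m}\le Ce^{\delta(T-s)}$ for all $T\ge s$ and $h<h_0$.
\end{theorem}

\begin{proof}
\emph{The free group.} The symbols of $\cA$ are $i\omega_\mp(\xi)$, where
\[
\omega_\mp'=\frac2h\big(1\mp(1+h\xi^2)^{-3/2}\big),\qquad \omega_-'\ge\frac{2\xi^2}{1+h\xi^2},\qquad\omega_+'\ge\frac2h .
\]
As in \cite{KPV}, the substitution $\xi\mapsto\omega(\xi)$ and Plancherel's theorem in $T$ give
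\[
\int\big|e^{iT\omega(-i\p)}g(X)\big|^2dT=\frac1{2\pi}\int\frac{|\hat g|^2}{\omega'}\,d\xi\qquad\text{for every }X .
\]
Consequently
\begin{equation}\label{sm1}
\|J\p\,e^{T\cA}Z\|_{L^\infty_XL^2_T}\le\|Z\|_2 .
\end{equation}
If $\hat a$ is supported in $|\xi|\ge\Xi$, then also
\begin{equation}\label{sm2}
\|e^{T\cA}Z\|_{L^\infty_XL^2_T}\le(\Xi^{-1}+\ep)\|Z\|_2 .
\end{equation}

\emph{Intervals of length $L$.} The functions $\sup_{s\le T\le s+L}|\p^iu|$ are bounded in $L^1\cap L^2$, independently of $s$. The operators $J^2$ and $\ep\p J^2$ are convolutions with kernels of $L^1$ norm one. So on $[s,s+L]$,
\begin{equation}\label{Vb}
\|V^*g\|_{L^2_{X,T}}+\|Vg\|_{L^1_XL^2_T}\le C_L\|g\|_{L^\infty_XL^2_T},\qquad \|Vg\|_{L^1_XL^2_T}\le C_L\|g\|_{L^2_{X,T}} .
\end{equation}
The adjoint of \eqref{linEP} is $Y_T=\cA Y+\binom11V^*J\p(\be\cdot Y)$. Consider
\[
[Y]=\|Y\|_{L^\infty_TL^2_X}+\|J\p Y\|_{L^\infty_XL^2_T}
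\]
on an interval of length $L'\le1$, with final value $Y_0$. Duhamel's formula and \eqref{sm1} show that $[Y]$ is finite. With \eqref{Vb} they give $[Y]\le C\|Y_0\|_2+C\sqrt{L'}\,[Y]$. Taking $L'$ small and iterating, we get $[Y]\le C_L\|Y_0\|_2$ on intervals of length $L$. By duality, for $0\le T-s\le L$,
\begin{equation}\label{dual}
\|S(T,s)\|_{L^2\to L^2}\le C_L,\qquad \Big\|\int_s^TS(T,T')\,\be\,J\p g\,dT'\Big\|_2\le C_L\|g\|_{L^1_XL^2_T},
\end{equation}
uniformly in $s$ and $h$.

\emph{Splitting the data.} Let $\|Z\|_2=1$. Write $Z=(a^0,0)+Z^1$, where $a^0$ is the part of $a$ with frequencies $|\xi|<\Xi$. We have
\[
S(T,s)Z^1=e^{(T-s)\cA}Z^1+\int_s^TS(T,T')\,\be\,J\p\,V\big((1,1)\cdot e^{(T'-s)\cA}Z^1\big)\,dT' .
\]
By \eqref{sm2}--\eqref{dual}, $\|S(s+L,s)Z^1\|_2\le1+C_L(\Xi^{-1}+\ep)$.

Next let $z^0=S_0(T,s)a^0$. On $[s,s+L]$ it is bounded in each $H^l$, by a constant depending on $l$, $L$ and $\Xi$. On smooth functions, $\frac2h(1-J)=-\p^2+O(h)$ and $V=6u+O(h)$. Hence $(z^0,-\frac32huz^0)$ solves \eqref{linEP} with residual $O(h)$. By \eqref{dual} and Lemma \ref{lkdv},
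\[
\|S(s+L,s)(a^0,0)\|_2\le C_0(1+L)+C_{L,\Xi}\,h .
\]
Choose $L$ with $C_0(1+L)+3\le e^{\delta L/2}$, then $\Xi$ large, and then $h_0$ small. We obtain $\|S(s+L,s)\|_{L^2\to L^2}\le e^{\delta L/2}$ for every $s$. Thus $\|S(T,s)\|_{L^2\to L^2}\le Ce^{\delta(T-s)/2}$.

\emph{Derivatives.} The function $\p^lZ$ solves \eqref{linEP} with additional terms $\be J\p\,\tilde V\p^i(a+b)$, $i<l$. Here $\tilde V$ has the form of $V$, with $u$ replaced by one of its derivatives. On each unit time interval we estimate these terms by the second inequalities in \eqref{Vb} and \eqref{dual}. Induction on $l$ gives the bound $C(1+T-s)^le^{\delta(T-s)/2}$ in $H^l$.
\end{proof}

From now on $\delta=1/(20A)$, so that $2\delta<\gamma$. Let $\mathcal N(r)=J\p(G_h(r)-Vr)$. By \eqref{V} and $\|J\p\|\le1/\ep$, the map $\mathcal N$ has Lipschitz constant $C_M\ep$ on the ball $\|r-3u\|_{H^m}\le Mh$.

Suppose that $U$ is a solution, that $\tilde U$ satisfies \eqref{scaled} with residual $\mathcal R$, and that both first components lie in this ball on $[s,T]$. Theorem \ref{growth} and Gronwall's inequality give, for small $h$,
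\begin{equation}\label{stab}
\|(U-\tilde U)(T)\|\le Ce^{2\delta(T-s)}\|(U-\tilde U)(s)\|+C\int_s^Te^{2\delta(T-T')}\|\mathcal R(T')\|\,dT' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\tilde U=U^a$, and note that $r^a=3u+O(h)$ for $T\le A\ell$. As long as $\|U-U^a\|\le h$, the estimates \eqref{resid}, \eqref{start} and \eqref{stab} give
\begin{equation}\label{err}
\|U-U^a\|\le Ch^3\ell\,e^{4\delta A\ell}=Ch^{14/5}\ell\le h^{11/4}.
\end{equation}
By continuity, $U$ exists and satisfies \eqref{err} on all of $[T_0,A\ell]$.

For $A_0\ell\le T\le A\ell$, apply Lemma \ref{match} to $\bar r$ and \eqref{scat} to $z$. Since $R_c=3Q_c+O(h)$, Taylor's formula gives
\[
r^a=\sum_jR_{c_j^+}(\cdot-X_j)+h^2w+o(h^2)
\]
in every $H^l$, with $c_j^+=c_j+\frac13h^2\bar\beta_j$ and $X_j=c_jT+\xi_j^+(h)-\frac13h^2\beta_j(T)$. By \eqref{tw}, $F[r^a]=\sum c_j^+R_{c_j^+}(\cdot-X_j)+O(h^2)$. So the remainder $\eta=U-\sum\bR_{c_j^+}(\cdot-X_j)$ satisfies
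\begin{equation}\label{eta}
\|\eta-h^2(w,w)\|=o(h^2),\qquad \|\eta_2-\eta_1\|_2=O(h^{11/4}).
\end{equation}
This proves \eqref{out}. The statements about $f$ are Corollary \ref{nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $G_h$ is almost additive, $\bR^-$ satisfies \eqref{diag} with a residual $\mathcal R=O(e^{\gamma T})$. Its first component $r^-$ is $3u+O(h)$ for $T\le-A_0\ell$. On that half-line, the correction $\zeta$, written in the variables $(a,b)$, should solve
\[
\zeta(T)=\int_{-\infty}^TS(T,s)\Big\{\be\big(\mathcal N(r^-+\zeta_1+\zeta_2)-\mathcal N(r^-)\big)-\mathcal R\Big\}\,ds .
\]
Use the norm $\sup e^{-\gamma T}\|\zeta(T)\|_{H^m}$. On a ball of large fixed radius we have $\|\zeta(T)\|_{H^m}=O(h^5)$. By Theorem \ref{growth}, the right side maps this ball into itself and contracts with constant $O(\ep)$.

The resulting solution $U_h$ is within $O(h^5)$ of $\bR^-$ at $T=-A_0\ell$. So it continues to $T=A\ell$ and satisfies \eqref{err}. If $\tilde U$ is another solution with the same decay, \eqref{stab} applies at very negative times. Letting $s\to-\infty$ gives $\tilde U=U_h$.

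We now know that $r$, $\nu$ and $p$ equal $3u(X,T)+O(h)$ in $H^m$ for all $T\le A\ell$. Hence $n-1$, $v$ and $\varphi$ equal $3hu(X,T)+O(h^2)$. It remains to compare $X$ with $\ep(x-t)$. From $x=y+\int_{-\infty}^tv\,dt'$ we get
\[
\ep(x-t)-X=2\int_{-\infty}^T\nu(\ep y-2s/h,\,s)\,ds .
\]
The function $\nu$ is a uniformly localized function plus a remainder whose supremum over $X$ has time integral $O(h^2\ell^2)$. The path of integration crosses each soliton with speed at least $2/h$, so the localized part contributes $O(h)$. Thus $\ep(x-t)=X+O(h)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The derivative of the map $P\mapsto1/n$ in \eqref{lag} is $\p_ye^{-\varphi}\p_y-e^{-\varphi}/n$, which is symmetric. Hence $B_h$ is the gradient of $\mathcal B(r)=\int_0^1\langle B_h(sr),r\rangle\,ds$. Put
\[
\cI=\int r\nu\,dX,\qquad \cH=\frac1h\|\nu-r\|_2^2+2\mathcal B(r).
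\]
Then \eqref{scaled} reads $r_T=-\p\nabla_\nu\cH$, $\nu_T=-\p\nabla_r\cH$. So $\cH$ is conserved and, by translation invariance, so is $\cI$. The solitary waves satisfy $\nabla\cH=c\nabla\cI$. Since $\int(3Q_c)^2=6c^{3/2}$, we have
\[
\frac d{dc}\cI(\bR_c)=9c^{1/2}+O(h),\qquad \frac d{dc}\cH(\bR_c)=9c^{3/2}+O(h).
\]

Write $\bR_j=\bR_{c_j^+}(\cdot-X_j)$, with first component $R_j$. We impose
\begin{equation}\label{orth}
\langle\eta,\nabla\cI(\bR_j)\rangle=0,\qquad\langle\eta_1,\p R_j\rangle=0,\qquad j=1,2 .
\end{equation}
For the parameters found above, these four quantities are $o(h^2)$, by \eqref{eta} and \eqref{airy}. Their Jacobian with respect to $(c_j^+,X_j)$ tends to an invertible diagonal matrix. So a change of size $o(h^2)$ in the parameters achieves \eqref{orth}, and this change preserves \eqref{eta}.

Now expand $\cI$ and $\cH$ about $\bR_1+\bR_2$. For $|T|\ge A_0\ell$, both functionals and their gradients are additive over the waves up to $O(h^5)$. By \eqref{orth}, the terms linear in $\eta$ are therefore $o(h^4)$. The quadratic term of $\cI$ is $h^4\|f\|_2^2+o(h^4)$. By \eqref{V}, the second order remainder of $\cH$ is
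\[
\frac1h\|\eta_2-\eta_1\|_2^2-\|J\p\eta_1\|_2^2+\langle J^2V\eta_1,\eta_1\rangle+O(h^5)=-h^4\|f'\|_2^2+o(h^4).
\]
Here we used \eqref{eta}, and the fact that $Vw\to0$ by \eqref{airy}. Comparing with the values before the collision, we find
\begin{align*}
\sum_j\big(9k_j+O(h)\big)(c_j^+-c_j)&=-h^4\|f\|_2^2+o(h^4),\\
\sum_j\big(9k_j^3+O(h)\big)(c_j^+-c_j)&=h^4\|f'\|_2^2+o(h^4).
\end{align*}
Solving these two equations proves the theorem.
\end{proof}

\section{Conclusions}\label{conclusion}

Two conclusions follow for waves of small amplitude. First, the KdV multi-solitons approximate exact plasma waves uniformly on an infinite time interval containing the collision. Second, the collision of two waves is elastic through relative order $\ep^2$ and inelastic at relative order $\ep^4$, whatever the fixed ratio $c_1/c_2<1$.

The evidence in \cite{LS}, and in the later study \cite{HNS}, was numerical. Li and Sattinger compared the relative amplitude of their tail with the sixth power of the wave number. Theorem \ref{thm2} shows that the sixth power is the absolute scale of the tail, and that its relative scale is the fourth power. The tail thus belongs to the third term of the expansion, which is where Zou and Su \cite{ZS} found it for water waves. The transfer in Theorem \ref{thm3} has the direction observed for water waves by Fenton and Rienecker \cite{FR}.

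Kodama \cite{K} and Hiraoka and Kodama \cite{HK} identified the obstacle $\mu$ as the source of inelasticity. They obtained the radiated energy and the shifts of the soliton parameters by formal perturbation theory, and the ion acoustic equations are among the examples in \cite{HK}. Zarmi \cite{Z} carried the formal expansion one order further. The mechanism is theirs. What is added here is the proof that it governs exact solutions of \eqref{plasma}, and that the radiation integral never vanishes identically for two waves.

Guo and Pu \cite{GP} justified the KdV limit of \eqref{plasma} on bounded intervals of $T$. On such an interval the overlap of the solitons does not tend to zero with $\ep$, and it hides a defect of order $\ep^4$. The results on unbounded intervals that we know of concern a single wave. They include linear stability \cite{HSch} and conditional asymptotic stability \cite{BCM}. Pure multi-solitons have been constructed for generalized KdV equations \cite{M}, for the Fermi--Pasta--Ulam lattice \cite{Mi}, and for well separated water waves with surface tension \cite{MRT}. The construction from infinity in Theorem \ref{thm1} follows that general plan. Theorem \ref{growth} takes the place of the usual stability estimates, and it requires no sign for the energy.

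Martel and Merle described inelastic collisions for the quartic KdV equation when the ratio of the speeds is near $0$ or near $1$ \cite{MM1,MM2}. With Mizumachi they treated the BBM equation when one wave is small \cite{MMM}. The use of two conservation laws in Theorem \ref{thm3} comes from that work. Liu and Yang \cite{LY}, extending \cite{MM3}, recently excluded pure two-solitons of the quartic equation for every ratio, by an argument which does not measure the defect. The pole in Theorem \ref{pole} is related to the method of \cite{MM3,LY}: it too records the scattering of the tail of one soliton by another.

Some questions remain open. The waves treated here are small, and the outgoing state is followed only up to $T=A\log(1/h)$, although $A$ is arbitrary. We do not know whether $U_h$ stays smooth for all later time; solutions of \eqref{plasma} can break down in general \cite{BCK}. Uniqueness in Theorem \ref{thm1} is proved only among exponentially convergent solutions. For $N\ge3$ we have not decided whether $f$ can vanish on the exceptional set of speeds.

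\end{document}
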